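# Fully Dynamic Planar Width in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact width of a planar point set under arbitrary insertions and deletions in deterministic $2^{O(\sqrt{\log n})}$ amortized time per update. The previous best bound was Chan's $O(\sqrt n\log^3 n)$, from 2001. Our bound also holds for the minimum-perimeter enclosing rectangle. For the minimum-area enclosing rectangle we obtain $O(n^{3/4+\varepsilon})$, and we show that $O(n^{1/2-\varepsilon})$ is impossible under the OMv conjecture. The starting point is to treat rotating calipers as a retroactive data structure whose time axis is the angle.

## 1. Introduction

The *width* of a planar point set is the smallest distance between two parallel lines enclosing it. Convex hulls can be maintained in $O(\log^2 n)$ time per update [OvL]. Width has been much harder, because one update can change linearly many antipodal pairs.

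### Previous results

Agarwal and Sharir [AS] solved the offline problem of comparing the width with a fixed threshold. Eppstein [Epp] maintained the exact width in $O(n^\varepsilon)$ amortized time under insertions only or deletions only, and asked for an efficient fully dynamic algorithm. Chan [Ch1] gave a fully dynamic algorithm with $O(\sqrt n\log^3 n)$ amortized update time. To our knowledge this has not been improved; see also the account in [Ch3].

For enclosing rectangles of arbitrary orientation, Chan [Ch2] obtained worst-case update times $\tilde O(n^{1/2})$ for minimum perimeter and $\tilde O(n^{5/6})$ for minimum area. These hold in the *semi-online* model, where a point's deletion time is revealed when it is inserted. Dallant and Iacono [DI1] list them as the best known bounds and call the absence of conditional lower bounds a major open problem.

### New results

Updates are arbitrary online insertions and deletions, and $n$ is the current number of points. The algorithms run on a real RAM with square roots and need no general-position assumption.

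**Theorem 1.** The width and a minimum-perimeter enclosing rectangle can be maintained deterministically in $2^{O(\sqrt{\log n})}$ amortized time per update.

More generally, fix $c$, let $P_1,\dots,P_c$ be dynamic point sets, and let $K$ be the Minkowski sum of their convex hulls. With the same update time, the following query takes $2^{O(\sqrt{\log n})}$ time: given a point $q$, decide whether $q\in K$, and if so return its distance to $\partial K$.

The general statement includes the penetration depth of two dynamic convex hulls under a query translation.

**Theorem 2.** For a threshold $r\ge0$ fixed in advance, one can maintain whether the width is at least $r$ in $O(\log^6 n)$ amortized time per update.

**Theorem 3.** Let $\varepsilon>0$.

(a) A minimum-area enclosing rectangle can be maintained in $O(n^{3/4+\varepsilon})$ amortized time per update.

(b) Under the OMv conjecture [HKNS], its area cannot be maintained with $O(n^{1/2-\varepsilon})$ amortized update and query time, even for $O(\log n)$-bit integer coordinates.

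### Ideas and credit

Henzinger and Wu [HW] build fully retroactive graph structures from a balanced tree over time. Each edge is assigned to the maximal nodes covered by its *lifespan*, and each node keeps a small summary. They point to [DIL] for a precursor.

We apply this idea with direction as time. The lifespan of a point is the interval of directions in which it is extreme. One update can change many lifespans, so we measure them within $O(\log n)$ deletion-only groups. This is the logarithmic method [BS], used for hulls in [Ch4]. Section 3 shows that the whole history of the calipers can then be repaired with polylogarithmically many cut-and-paste operations.

Section 4 shows how to search that history. Finding a nearest edge is a three-dimensional problem [Epp], and we cannot afford to maintain the corresponding polytope. We store only common tangents of triples of blocks, which narrow any search to two blocks. Two-candidate reductions also appear in compact Voronoi diagrams [MKS] and planar distance oracles [CGMW].

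The lower bound lays a matrix along the time axis, as in [HW], and masks its columns, as in [DI2].

## 2. Persistent sequences

Fix a constant $c$. A *site* is a pair $(t,z)\in[-1,1]\times\mathbb R^c$, and $t$ is its *time*. A *sequence* is a list of sites with strictly increasing times. Its *span* is the closed interval from its first time to its last. It *represents* the function on its span obtained by linear interpolation. A *shear* by an affine map $\lambda:\mathbb R\to\mathbb R^c$ replaces each site $(t,z)$ by $(t,z+\lambda(t))$.

We store sequences in leaf-oriented AVL trees with immutable nodes. Every pointer, including the pointer to a root, carries an affine *tag*. The sequence of an internal node is the concatenation of its children's sequences, each sheared by the tag on its pointer. Nodes also store their height, size and span.

A shear changes only the root pointer. Splitting and concatenation use the standard AVL algorithms with path copying. Whenever they open a node, they add the incoming tag to copies of its two child pointers.

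For sequences of length at most $L$, each of the following therefore takes $O(\log L)$ time, creates $O(\log L)$ nodes, and leaves its inputs intact:

- accessing a site by rank;
- shearing;
- restricting the represented function to a subinterval, adding sites at its ends;
- gluing two functions that agree at a common endpoint.

A node's sequence never changes. We may thus *annotate* a node when it is created, at which point all its descendants are already annotated.

## 3. Retroactive rotating calipers

**Proposition 4.** Let $\mathcal L_1,\dots,\mathcal L_c$ be initially empty sets of lines (affine functions of $t$) that undergo at most $N$ updates in total. Whenever all the sets are nonempty, we can provide a sequence representing $(\max\mathcal L_1,\dots,\max\mathcal L_c)$ on $[-1,1]$. In total this creates $O(N\log^4N)$ sequence nodes and takes $O(N\log^5N)$ time. Every sequence created has length $O(N\log^2N)$.

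The rest of this section is the proof. Lines of $\mathcal L_i$ have *color* $i$.

### Chains and lifespans

Partition each color into groups. An insertion creates a group of rank 0. Two groups with the same color and rank are replaced by a new group of the next rank, containing their surviving lines. A deletion removes the line from its group. There are at most $k=O(\log N)$ groups at any moment, and each inserted line belongs to $O(\log N)$ groups overall.

The *chain* of a nonempty group is its upper envelope on $[-1,1]$. It consists of *pieces*. A piece is a line together with its *lifespan*, the maximal interval, of positive length, on which it forms the chain. We keep each chain's pieces in a search tree. A modified piece counts as removed and added, and so do all pieces involved in a merge.

Deleting a line removes at most one piece, extends at most two, and may expose lines that had no piece. An exposed line keeps a piece until it is deleted. Hence a group that starts with $m$ lines has $O(m)$ piece changes over its life, and there are $O(N\log N)$ piece changes overall.

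The structure of [OvL] maintains an upper envelope as a searchable list in $O(\log^2N)$ time per update. One copy per group finds all the changes in $O(N\log^3N)$ total time.

### Tables

Consider a family of colored convex piecewise-linear functions on an interval $I$. For each color $i$ present, let $f_i$ be the maximum of the functions of that color. The family's *table* contains, for every subset $C$ of the colors present, a sequence representing
$$H_C=\sum_{i\in C}f_i\,e_i\qquad\text{on }I,$$
where $e_i$ is the $i$-th unit vector. In particular $H_\emptyset=0$.

**Adding a line.** Suppose a line $\ell$ of color $i$ joins the family. If color $i$ was absent, put $J=I$. Otherwise put $J=\{t\in I:\ell(t)\ge f_i(t)\}$. By convexity $J$ is an interval. We find it by binary searches in $H_{\{i\}}$, first for the minimum of $f_i-\ell$ and then for a zero on each side.

If $J$ has at most one point, nothing changes. Otherwise, for each $C\ni i$ the new function is
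$$H'_C=\begin{cases}H_{C\setminus\{i\}}+\ell\, e_i&\text{on }J,\\ H_C&\text{elsewhere.}\end{cases}$$
This takes $O(1)$ restrictions, shears and gluings. It introduces at most two new site times into the table, namely the endpoints of $J$.

### The time tree

The endpoints of all lifespans created so far cut $[-1,1]$ into $O(N\log N)$ intervals. These are the leaves of an ordinary AVL tree. For a node $v$, let $I_v$ be the union of its leaves. A chain is *active* at $v$ if one of its current lifespans has an endpoint in the interior of $I_v$.

*Node $v$ stores the table, on $I_v$, of the chains active at $v$.*

No chain is active at a leaf. Let $v$ be an internal node and $w$ a child of $v$. Every chain active at $w$ is active at $v$. A chain active at $v$ but not at $w$ coincides on $I_w$ with one piece, whose lifespan contains $I_w$ but not $I_v$. These are exactly the pieces that [HW] would assign to $w$, and we find them by searching the at most $k$ chains.

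To compute the table of $v$, add these lines to the table of each child and glue the two results. The required output is obtained from the root's table by adding the inactive chains, each of which is a single line.

**Lengths.** Suppose the interior of $I_v$ contains $m_v$ cut points. Then its table uses at most $2+(4k+1)m_v$ distinct site times. This follows by induction: for children $w,w'$ we have $m_v=m_w+m_{w'}+1$, the added lines contribute at most $4k$ times, and the children share one time. Cut points are never removed, so the bound remains valid later. All lengths are therefore $O(N\log^2N)$. Computing one table creates $O(\log^2N)$ sequence nodes and takes $O(\log^3N)$ time.

### Updates

Call the endpoints of the pieces removed or added by an update *dirty*. Insert the new cut points into the time tree. Then recompute, bottom-up, the tables of all nodes that were created or rotated, or that have a dirty time in their interior. There are $O(\log N)$ such nodes per dirty time.

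Every other node $v$ still has a correct table. Indeed, any removed or added piece that meets the interior of $I_v$ must cover $I_v$. A chain active at $v$ before the update has no piece covering $I_v$, so all its pieces meeting the interior survive. It is therefore still active and unchanged on $I_v$. The same argument in reverse applies to chains active after the update.

Thus $O(N\log^2N)$ tables are computed in total, which proves Proposition 4. ∎

## 4. Searching a sequence

In this section we replace each vector $z$ by the sum of its coordinates. Sites become points $s=(t_s,z_s)$ in the plane, and tags become scalar affine functions. Let
$$\omega(t)=\sqrt{1+t^2},\qquad V=\{a_0+a_1t+a_2\,\omega(t):a_0,a_1,a_2\in\mathbb R\}.$$

**Proposition 5.** For sequences of length $N^{O(1)}$, each new node can be annotated in $2^{O(\sqrt{\log N})}$ time so that the following query takes $2^{O(\sqrt{\log N})}$ time: given a sequence and a line $\ell$, find a site minimizing $(z_s-\ell(t_s))/\omega(t_s)$.

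Every member of $V$ is affine, strictly convex or strictly concave. So a nonzero member has at most two zeros. Consequently, exactly one member passes through any three sites with distinct times.

A site $s$ *violates* $\varphi\in V$ if $z_s<\varphi(t_s)$. We call $\varphi$ *tangent* to a sequence $X$ if no site of $X$ violates it and some site of $X$ lies on it.

**Lemma 6 (elimination).** Let $X_1,X_2,X_3$ have disjoint spans, in left-to-right order. Suppose we know a common tangent $\psi\in V$ and sites $s_i\in X_i$ on it. Given $\varphi\in V$ violated by none of $s_1,s_2,s_3$, we can find in $O(1)$ time an index $i$ such that no site of $X_i$ violates $\varphi$.

*Proof.* Let $d=\varphi-\psi$, and let $t_i$ be the time of $s_i$. Then $d(t_i)\le0$ for $i=1,2,3$. It suffices to find $i$ with $d\le0$ on the span of $X_i$.

If $d$ is convex, then $d\le0$ on $[t_1,t_3]$, so take $i=2$. Otherwise $d$ is concave, and $d(t)\le d'(t_2)(t-t_2)$ for all $t$. Take $i=1$ if $d'(t_2)\ge0$, and $i=3$ otherwise. ∎

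### The annotation

Let $h=O(\log N)$ bound the heights of all sequence trees. Put $\gamma=\lceil\sqrt{\log N}\rceil$ and $b=2^\gamma$.

The *blocks* of a node are its descendants at depth $\gamma$ and its leaves at smaller depth, each taken with its accumulated tag. They partition the node's sequence into at most $b$ consecutive parts.

For every triple of blocks, the node stores a common tangent and one site of each block on it. Lemma 8 shows that these exist. Shearing by $\lambda$ turns a common tangent $\psi$ into the common tangent $\psi+\lambda\in V$, so the annotation can be used under any tag.

### Sweeps

A *sweep* of a sequence $X$ assigns to each $s\in X$ a function $\varphi_s\in V$ passing through $s$. Any two of these functions must be either identical or strictly ordered throughout the span of $X$. We can compare them by evaluating at one time in the span. Evaluating at $t_s$ shows that
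$$s\text{ violates }\varphi_{s'}\iff\varphi_s<\varphi_{s'}.\tag{1}$$
In particular, the lowest function of a sweep is tangent to $X$.

**Lemma 7 (search).** Let $X$ be stored in a fully annotated tree. For any sweep of $X$, we can find a site $s$ with lowest $\varphi_s$ using $E=O(b\,2^{h/\gamma})$ evaluations of the map $s\mapsto\varphi_s$ and $O(E)$ further time.

*Proof.* At a leaf, evaluate its site. Otherwise list the blocks. While at least three blocks remain, do the following.

1. Take any three remaining blocks and evaluate the sweep at the three sites stored for this triple.
2. Record the lowest of the three functions, $\varphi$, as a candidate.
3. By (1), none of the three sites violates $\varphi$. Use Lemma 6 to find one of the three blocks with no violator of $\varphi$, and discard it.

By (1), a discarded block has no function lower than the recorded candidate. Recurse into the at most two remaining blocks, and return the lowest function seen, with its site.

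Each call makes $O(b)$ evaluations and does $O(b)$ other work. The recursion has degree at most two and depth at most $\lceil h/\gamma\rceil$. ∎

**Lemma 8 (common tangents).** Any three sequences with pairwise disjoint spans have a common tangent in $V$. If their trees are fully annotated, we can compute one, with a site of each sequence on it, in $O(E^3)$ time.

*Proof.* We prove existence and the time bound $O(E^j)$ by induction on the number $j\le3$ of sequences with more than one site. For $j=0$, interpolate.

Otherwise name the sequences $X,Y,Z$, in any left-to-right order, so that $|X|>1$. For $s\in X$, let $\varphi_s$ be the common tangent of $\{s\},Y,Z$ given by induction. We claim that this is a sweep of $X$.

Consider $d=\varphi_s-\varphi_{s'}$. It is nonnegative at a site of $Y$ lying on $\varphi_s$, and nonpositive at a site of $Y$ lying on $\varphi_{s'}$. So it has a zero in the span of $Y$. Likewise it has a zero in the span of $Z$. Unless $d$ vanishes identically, it has no third zero, and so it has constant nonzero sign on the span of $X$. This proves the claim.

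The lowest $\varphi_s$ is tangent to all three sequences. Lemma 7 finds it with $E$ evaluations, each costing $O(E^{j-1})$. ∎

*Proof of Proposition 5.* When an internal node is created, its blocks are already fully annotated. By Lemma 8, annotating it costs
$$O(b^3E^3)=O\big(2^{6\gamma+3h/\gamma}\big)=2^{O(\sqrt{\log N})}.$$
For a query, let $r_s=(z_s-\ell(t_s))/\omega(t_s)$ and $\varphi_s=\ell+r_s\omega$. This is a sweep because $\omega>0$. Apply Lemma 7. ∎

## 5. The upper bounds

We work in phases. A phase that begins with $n$ points builds a new structure by inserting them, and lasts for $\max(1,\lfloor n/2\rfloor)$ updates. So we may take $N=\Theta(n+1)$ in Proposition 4. The amortized number of new sequence nodes per update is then $O(\log^4n)$.

Map each point $p\in P_i$ to the line $\ell_p(t)=\langle p,(1,t)\rangle$ of color $i$, and let $f_i$ be the upper envelope of that color. The vectors $(1,t)$ with $|t|\le1$ cover a quarter of all directions. We keep four rotated copies of the structure to cover them all.

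### Proof of Theorem 1

Annotate all nodes by Proposition 5. The amortized update time is $2^{O(\sqrt{\log n})}$.

Let $h_K(u)=\max_{x\in K}\langle x,u\rangle$. The quantity
$$\min_{\|u\|=1}\big(h_K(u)-\langle q,u\rangle\big)$$
is negative if $q\notin K$, and equals the distance from $q$ to $\partial K$ otherwise. At $u=(1,t)/\omega(t)$, the expression being minimized equals $G(t)/\omega(t)$, where $G=\sum_if_i-\ell_q$.

Proposition 5 gives the minimum $r$ of $G/\omega$ over the sites. If $r<0$, then $q\notin K$. If $r\ge0$, then $G-r\omega$ is nonnegative at the sites and concave between consecutive sites. So $r$ is the minimum over the whole quarter. The four copies together answer the query and give a minimizing direction.

For the width of $P$, take $P_1=P$, $P_2=-P$ and $q=0$. Then $h_K(u)$ is the extent of $P$ in direction $u$.

For the perimeter, let $P_1,\dots,P_4$ be the successive rotations of $P$ by $\pi/2$, and take $q=0$. Then $h_K(u)$ is half the perimeter of the bounding rectangle with orientation $u$. The four coordinates of the optimal site give the rectangle's sides. ∎

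*Remark.* Theorem 1 also holds on a word RAM for $O(\log n)$-bit integer inputs. Site times are $\pm1$ or crossings of two input lines. Each accumulated tag is a sum of polynomially many input lines. So every test is the sign of a constant-size expression with square roots in $O(\log n)$-bit numbers, which can be decided in polylogarithmic time.

### Proof of Theorem 2

Use the sequences for the width. By the concavity argument above, the width is at least $r$ exactly when $z_s-r\omega(t_s)\ge0$ at every site.

Replace $z_s$ by this difference, an operation that commutes with shears. Repeat Section 4 with $V$ replaced by the affine functions, triples replaced by pairs, and $\gamma=1$.

Elimination now works for two blocks. The function $d$ is affine and nonpositive at both stored sites. It is therefore nonpositive on the left block if its slope is nonnegative, and on the right block otherwise. The search follows a single path, so $E=O(\log n)$.

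A nonzero affine function has at most one zero. Hence the proof of Lemma 8, with $Z$ omitted, finds a common tangent of two blocks in $O(E^2)=O(\log^2n)$ time. A sweep by horizontal lines finds the lowest site. Annotating $O(\log^4n)$ nodes per update gives the bound. ∎

### Proof of Theorem 3(a)

We use the following known result [AM, Mat]. A set of $m$ points in $\mathbb R^d$ can be preprocessed in $O(m^{1+\varepsilon})$ time so that a point minimizing a query linear function is found in $O(m^{1-1/\lfloor d/2\rfloor+\varepsilon})$ time.

Take the four rotations of $P$ as above, and put $x=f_1+f_3$ and $y=f_2+f_4$. The bounding rectangle at time $t$ has area $xy/(1+t^2)$. Between consecutive sites, $x/\omega$ and $y/\omega$ are nonnegative sinusoids in $\theta=\arctan t$. Their product is log-concave in $\theta$, so the minimum area is attained at a site.

Map each site to the point
$$\frac{(xy,\;x,\;tx,\;y,\;ty,\;t,\;1)}{1+t^2}\in\mathbb R^7.$$
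After a shear, the site's area becomes $(x+a_0+a_1t)(y+a_2+a_3t)/(1+t^2)$. This is an affine function of the mapped point, because $t^2/(1+t^2)=1-1/(1+t^2)$.

Annotate each node having at most $B=n^{3/4}$ sites with the cited structure for $d=7$. This costs $O(B^{1+\varepsilon}\log^4n)$ amortized time per update.

The output tree has logarithmic height and $\tilde O(n/B)$ nodes of size greater than $B$ at each depth. It therefore decomposes into $\tilde O(n/B)$ annotated subtrees. Querying each under its accumulated tag costs $\tilde O((n/B)B^{2/3+\varepsilon})$ in total. Both costs are $O(n^{3/4+\varepsilon})$. ∎

## 6. The lower bound for minimum area

In the OMv problem we are given an $m\times m$ Boolean matrix $M$, followed by $m$ Boolean vectors $v$. Each Boolean product $Mv$ must be output before the next vector arrives. The conjecture [HKNS] says that no algorithm with error probability at most $1/3$ does this in $O(m^{3-\varepsilon})$ total time, for any $\varepsilon>0$.

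We solve OMv with $O(m^2)$ updates and queries on $\Theta(m^2)$ points. Each matrix entry gets its own orientation. One extra point masks a column, and two extra points select a row. Assume throughout that $m$ is large.

### Parameters

Let $\delta=1/(100m^2)$ and $\eta=m^{-8}$. For integers $|k|\le10m^2$, let $\theta_k=k\delta$.

For $k=(j-1)m+i$ with $1\le i,j\le m$, put $r_k=i$ and $\mu_k=M_{ij}$, and say that $k$ lies in column $j$. For all other $k$, put $r_k=\mu_k=0$. Define
$$g_k=2-\cos^2\theta_k,\qquad \alpha_k=-\frac{g_kr_k\eta}{\cos\theta_k},\qquad \beta_k=\sqrt{1+\alpha_k^2+g_kr_k^2\eta^2+(1-\mu_k)\eta^2}.$$
Let $\rho_k=\beta_k-\alpha_k$ and $\sigma_k=\beta_k+\alpha_k$. Both are $1+O(m\eta)$.

For a row $i$, put $s=i\eta$ and $A_i=1-2s^2$. Expanding $\beta_k^2-(s\cos\theta_k-\alpha_k)^2$ gives
$$(\rho_k+s\cos\theta_k)(\sigma_k-s\cos\theta_k)=A_i+\eta^2\big(g_k(i-r_k)^2+1-\mu_k\big).\tag{2}$$
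This equals $A_i$ if $r_k=i$ and $\mu_k=1$. Otherwise it is at least $A_i+\eta^2$.

### The points

Let $u(\theta)=(\cos\theta,\sin\theta)$, let $R$ be the rotation by $\pi/2$, and let $o=(-\frac12,0)$. For each pair of consecutive indices $k,k+1$, define points $x_k$ and $y_k$ by
$$\langle x_k-o,u(\theta_l)\rangle=\rho_l,\qquad\langle y_k-o,u(\theta_l)\rangle=\sigma_l\qquad(l=k,k+1).$$
To compute $(Mv)_i$ we use three kinds of points.

- **Permanent points:** all $x_k$, all $Ry_k$, and the four corners $(\pm0.49,\pm0.49)$.
- **Masks:** for each $j$ with $v_j=0$, the point $p_j=o+u(\zeta_j)/\cos(m\delta/2)$, where $\zeta_j=\big((j-1)m+\frac{m+1}2\big)\delta$.
- **Row selectors:** $q=(-\frac12-s,\,0)$ and $q'=(0,\,-\frac12+s)$.

Changing $v$ takes $O(m)$ updates, and changing $i$ takes four. So the total number of operations is $O(m^2)$.

We need two estimates. First, solving the defining equations shows that $x_k-o$ and $y_k-o$ are within $O(m\eta/\delta)=o(\delta^2)$ of $u(\theta_k+\delta/2)/\cos(\delta/2)$. Hence, for $l\notin\{k,k+1\}$,
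$$\langle x_k-o,u(\theta_l)\rangle,\ \langle y_k-o,u(\theta_l)\rangle\le1-\Omega(\delta^2)<\min(\rho_l,\sigma_l).\tag{3}$$

Second, $|\theta_l-\zeta_j|$ is at most $(m-1)\delta/2$ if $l$ lies in column $j$, and at least $(m+1)\delta/2$ otherwise. Hence
$$\langle p_j-o,u(\theta_l)\rangle\ \begin{cases}\ge1+\Omega(\delta^2)&\text{if $l$ lies in column }j,\\ \le1-\Omega(\delta^2)&\text{otherwise.}\end{cases}\tag{4}$$

Let $a(\theta)$ be the product of the extents of the point set in directions $u(\theta)$ and $Ru(\theta)$. The minimum area is $\min_{|\theta|\le\pi/4}a(\theta)$.

**Claim 9.** If $(Mv)_i=1$, the minimum area is at most $A_i$.

*Proof.* Choose $j$ with $M_{ij}=v_j=1$. Let $k=(j-1)m+i$ and $u=u(\theta_k)$, so that $0<\theta_k\le0.01$.

The points $x_k,q,Ry_k,q'$ have inner product at least $0.499$ with $u,-u,Ru,-Ru$, respectively. We check that they are extreme in these directions.

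- The corners reach at most $0.495$ in each of the four directions.
- The points $x_l$, the masks and $q$ reach at most $0.12$ in directions $\pm Ru$. The points $Ry_l$ and $q'$ reach at most $0.12$ in directions $\pm u$.
- In the first of these two families, only $q$ has negative inner product with $u$. In the second, only $q'$ has negative inner product with $Ru$.
- The remaining comparisons follow from (3) and (4), since $p_j$ is absent.

Thus $a(\theta_k)$ equals the left side of (2), which is $A_i$. ∎

**Claim 10.** If $(Mv)_i=0$, the minimum area is at least $A_i+\eta^4$.

*Proof.* For $0.1\le|\theta|\le\pi/4$, the corners alone give $a(\theta)\ge0.98^2(1+|\sin2\theta|)>1.1$.

For $\theta\in[\theta_k,\theta_{k+1}]$ we have
$$a(\theta)\ge F(\theta):=\langle x_k-q,u(\theta)\rangle\,\langle Ry_k-q',Ru(\theta)\rangle.$$
At the two endpoints, $F$ is given by (2), so it is at least $A_i$ there.

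Next, $a(\theta_l)\ge A_i+\eta^2$ for every $l$. This follows from (2) unless $r_l=i$ and $\mu_l=1$. In that case the column of $l$ is masked, and (4) gives
$$a(\theta_l)\ge(1+\Omega(\delta^2))(1-O(m\eta))\ge1+\eta^2.$$
The point set has bounded diameter, so $a$ is $O(1)$-Lipschitz. Therefore $a\ge A_i+\eta^2/2$ within distance $\eta^3$ of any $\theta_l$.

For the remaining $\theta\in[\theta_k,\theta_{k+1}]$, note that $F$ is a product of two positive sinusoids, so $(\ln F)''\le-2$. It follows that
$$\ln F(\theta)\ge\ln A_i+(\theta-\theta_k)(\theta_{k+1}-\theta)\ge\ln A_i+\eta^3\delta/2.$$
This implies $F(\theta)\ge A_i+\eta^4$. ∎

Finally, approximate every coordinate to within $\eta^5$ by a multiple of $\eta^5$. This takes polylogarithmic time per point and changes each $a(\theta)$ by $O(\eta^5)$. Comparing the minimum area with $A_i+\eta^4/2$ still determines $(Mv)_i$. Scaling by $\eta^{-5}=m^{40}$ gives $O(\log m)$-bit integer coordinates.

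An amortized time of $O(n^{1/2-\varepsilon})$ per operation, with $0<\varepsilon<1/2$, would now solve OMv in $O(m^{3-2\varepsilon})$ time. This proves Theorem 3(b). ∎

## 7. What remains open

We do not know whether the exact width admits polylogarithmic update time. The only superpolylogarithmic loss in our method comes from the two-way recursion in Lemma 7. Our update bounds are amortized, and worst-case versions remain open. For minimum area, a gap remains between the exponents $1/2$ and $3/4$.
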